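\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}\newcommand{\Gm}{\mathbb G_m}\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}\newcommand{\sZ}{\mathsf Z}
\newcommand{\gp}{\mathfrak p}\newcommand{\gq}{\mathfrak q}
\newcommand{\Bun}{\on{Bun}}\newcommand{\Bunt}{\widetilde{\on{Bun}}}
\newcommand{\Bunb}{\overline{\on{Bun}}}\newcommand{\Pic}{\on{Pic}}
\newcommand{\Pict}{\widetilde{\on{Pic}}}\newcommand{\Jac}{\on{Jac}}
\newcommand{\Eis}{\on{Eis}}\newcommand{\CT}{\on{CT}}\newcommand{\IC}{\on{IC}}
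\newcommand{\Hom}{\on{Hom}}\newcommand{\Ext}{\on{Ext}}\newcommand{\RG}{\on{R\Gamma}}
\newcommand{\SL}{\on{SL}}\newcommand{\Nm}{\on{Nm}}\newcommand{\Av}{\on{Av}}
\newcommand{\Irr}{\on{Irr}}\newcommand{\hgt}{\on{ht}}\newcommand{\pr}{\on{pr}}
\newcommand{\D}{\on{D}}\renewcommand{\H}{\on{H}}
\newcommand{\<}{\langle}\renewcommand{\>}{\rangle}
\newtheorem{Th}{Theorem}[section]\newtheorem{Pp}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}\newtheorem{Def}{Definition}[section]
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1}.}
\numberwithin{equation}{section}

\begin{document}

\title[Functional equation and theta-sheaves]{Twisted geometric Eisenstein series:\\ functional equation and theta-sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple simply-connected group and $X$ a smooth projective curve over an algebraically closed field. We prove the functional equation, conjectured by Lysenko, for geometric Eisenstein series twisted by an $n$-th root of the determinant line bundle. The regularity hypothesis of the conjecture has to be imposed along the roots inverted by the Weyl group element, and we show that the simple roots do not suffice. We then construct theta-sheaves for all $G$, $X$ and $n$ as residues of Eisenstein series, compute their constant terms, and prove their Hecke property for the principal $\SL_2$ of Arthur.
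\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection{} In \cite{L1} Lysenko carried the compactified Eisenstein series of Braverman and Gaitsgory \cite{BG} over to sheaves twisted by an $n$-th root of the determinant line bundle. Such sheaves are the geometric counterpart of automorphic forms on $n$-fold metaplectic covers. He described the twisted $\IC$-sheaf of Drinfeld's compactification and proved that Eisenstein series commute with Hecke functors.

Two questions were left open there. One is the functional equation (\cite{L1}, Conjecture~3.1), which was unknown even for $\SL_2$. The other is whether theta-sheaves exist for every group and every curve (\cite{L1}, Section~2.0.8). This paper answers both.

\subsubsection{} For $n=1$ the functional equation is proved in \cite{BG}. Following Laumon, it is reduced there to a Fourier transform between two dual generalized vector bundles. For $n>1$ the two spaces to be compared are no longer dual to each other. Later work on twisted or parabolic Eisenstein series, such as \cite{Ga, FH}, goes in other directions. For functions the functional equation is classical, see \cite{MW, Gao}. Sawin and Whitehead \cite{SW} obtain functional equations for the traces of Frobenius of related perverse sheaves in genus zero.

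For $n=1$ the theta-sheaf is the constant sheaf. For $n>1$ theta-sheaves were known, as far as we are aware, for the double cover of the symplectic group \cite{L3}, and for $\SL_2$ over $\PP^1$ \cite{L1}. Theta functions are residues of Eisenstein series \cite{KP, Gao2}. The idea that a geometric residue should be a stable perverse cohomology sheaf is due to V.~Lafforgue and Lysenko (\cite{LL}, Section~1.3).

\subsubsection{} We begin with the classical constant term argument in rank one. By the decomposition theorem it identifies the kernels of the two Eisenstein functors over the coarse moduli space of $T$-torsors, up to translation-invariant summands (these are discarded as in \cite{GL}). Over the stack $\Bun_T$ one must also match a Chern class, which traces of Frobenius do not detect. We match it on very unstable bundles and then propagate by Hecke functors.

The residue of the Eisenstein series is at first a possibly infinite combination of irreducible perverse sheaves. We show that it has one term for each central character. The argument combines purity of constant terms \cite{Br, DG} with positivity and self-duality, in the spirit of Lusztig's theory of canonical bases.

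\section{Main results}

\subsubsection{Notations} We follow \cite{L1}. The field $k$ is algebraically closed, $X$ has genus $g$ and canonical bundle $\Omega$, and $x\in X$ is a fixed point. Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup, $W$ the Weyl group, and $\Lambda$ the coweight lattice. Coroots are denoted $\alpha$ and roots $\check\alpha$. The component $\Bun_T^\mu$ consists of torsors of degree $-\mu$.

Let $\cL$ be the line bundle on $\Bun_G$ with fibre $\det\RG(X,\mathfrak g_\cF)^{-1}\otimes\det\RG(X,\mathfrak g\otimes\cO)$ at $\cF$. Let $n\ge 1$, let $\check h$ be the dual Coxeter number, and assume $N=2\check hn$ invertible in $k$. For a standard Levi subgroup $M$, write $\Bunt_M$ for the gerb of $N$-th roots of the restriction $\cL_M$ of $\cL$. Fix an injective character $\zeta:\mu_N(k)\to\Qlb^*$. The category $\D_\zeta(\Bunt_M)$ consists of the complexes on which $\mu_N(k)$ acts by $\zeta$. Tate twists are omitted.

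Put $\kappa=-2\sum_{\check\alpha>0}\check\alpha\otimes\check\alpha$, and let $\Lambda^\sharp$ be the lattice of $\mu\in\Lambda$ with $\kappa(\mu)$ divisible by $N$. It is the weight lattice of the dual group $\check G_n$ of \cite{FL}, whose maximal torus is $\check T^\sharp$. The simple roots of $\check G_n$ are $\delta\alpha$, where $\alpha$ is a simple coroot and $\delta$ is the denominator of $\kappa(\alpha,\alpha)/2N$. We write $J$ for the set of positive roots of $\check G_n$, $\rho_n$ for their half sum, $\Lambda_n$ for the root lattice, and $V^\nu(\eta)$ for the weight spaces of the irreducible module $V^\nu$. Let $\hgt:\Lambda^\sharp\to\frac12\ZZ$ be the linear form equal to $1$ on simple roots.

One has $\D_\zeta(\Bunt_T^\mu)=0$ for $\mu\notin\Lambda^\sharp$ (\cite{L2}, Proposition~2.1). Complexes on $\Bunt_T$ are taken bounded above, and are treated one component at a time. The twisted Drinfeld compactification carries maps $\Bunt_T\xleftarrow{\tilde\gq}\Bunb_{\tilde B}\xrightarrow{\tilde\gp}\Bunt_G$ and an irreducible perverse sheaf $\IC_\zeta$ on each component, and
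$$\Eis(\cS)=\tilde\gp_!(\tilde\gq^*\cS\otimes\IC_\zeta)[-\dim\Bun_T].$$

\subsubsection{The functional equation} A line bundle $\cA$ on $X$ and $\eta\in\Lambda^\sharp$ define an automorphism $y\mapsto\cA^\eta\cdot y$ of $\Bunt_T$, see Section~\ref{s_action}. The twisted action of $W$ on $\Bunt_T$ is $w*y=\Omega^{w\rho_n-\rho_n}\cdot{}^wy$. We write $w*\cS$ for the direct image of $\cS$ under it. On the set of components it induces
$$w\cdot\mu=w(\mu-\mu_0)+\mu_0,\qquad \mu_0=(2g-2)\rho_n .$$

\begin{Def} Let $\beta$ be a root of $\check G_n$, and let $a_\beta:\Bun_1\times\Bunt_T\to\Bunt_T$ be the map $(\cA,y)\mapsto\cA^\beta\cdot y$. A complex $\cS$ is \emph{$\beta$-regular} if $(a_\beta)_!\pr_2^*\cS=0$.
\end{Def}

\begin{Th}\label{ThA} Let $w\in W$. On the full subcategory of those $\cS\in\D_\zeta(\Bunt_T)$ which are $\beta$-regular for every $\beta\in J$ with $w\beta\notin J$, there is an isomorphism of functors
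$$\Eis(w*\cS)\cong\Eis(\cS).$$
\end{Th}

In particular the functional equation holds for all $w$ when $\cS$ is regular along all roots, as in \cite{BG}. Conjecture~3.1 of \cite{L1} asks for regularity along the simple roots only. Theorem~\ref{ThA} proves it as stated for $G=\SL_2$, and for simple reflections in any $G$. In general this correction of the hypothesis is necessary.

\begin{Pp}\label{PpC} Let $G=\SL_3$ and $g\ge1$. There are $w\in W$ and a complex $\cS$, regular along both simple roots, such that $\Eis(w*\cS)\not\cong\Eis(\cS)$.
\end{Pp}

\subsubsection{Theta-sheaves} Let $\cK$ be the Hecke eigen-sheaf on $\Bunt_T$ for the trivial $\check T^\sharp$-local system (\cite{L2}, Proposition~2.2), shifted so as to be perverse. Let $\cK^\mu$ be its restriction to $\Bunt_T^\mu$. For the diagram $\Bunt_T^\mu\xleftarrow{\gq}\Bun_B^\mu\times_{\Bun_G}\Bunt_G\xrightarrow{\gp}\Bunt_G$ set
$$\CT^\mu=\gq_!\gp^*[\dim\Bun_B^\mu-\dim\Bun_T],\qquad a(\mu)=2\hgt(\mu)+(1-g)|J| .$$

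\begin{Th}\label{ThB} There are pairwise non-isomorphic irreducible perverse sheaves $\Theta_z\in\D_\zeta(\Bunt_G)$, indexed by $z\in\Lambda^\sharp/\Lambda_n$, with the following properties.

\noindent i) For every dominant $\nu\in\Lambda^\sharp$ one has on $\Bunt_G\times X$
$$\H^\nu_G(\Theta_z)\cong\bigoplus_\eta V^\nu(\eta)\otimes(\Theta_{z-\nu}\boxtimes\Qlb[1])[2\hgt(\eta)].$$
ii) $\CT^\mu(\Theta_z)\cong\cK^\mu[-a(\mu)]$ for $\mu\in z$, and $\CT^\mu(\Theta_z)=0$ otherwise.

\noindent iii) Fix $m\ge0$ and a quasi-compact open $U\subset\Bunt_G$, and let $\mu\in z$ be sufficiently dominant. Over $U$, the sheaf ${}^p\H^i(\Eis(\cK^\mu))$ vanishes for $i>a(\mu)$, equals $\Theta_z$ for $i=a(\mu)$, and is a multiple of $\Theta_z$ for $i\ge a(\mu)-m$.
\end{Th}

Thus $\bigoplus_z\Theta_z$ has the Hecke property for the trivial $\check G_n$-local system and the principal homomorphism $\SL_2\to\check G_n$. For $\SL_2$ it also measures the failure of the functional equation for the irregular complex $\cK$.

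\begin{Cor}\label{CorD} Let $G=\SL_2$, let $s$ be the reflection, and let $\mu\in z$ with $r=2\hgt(\mu-\mu_0)>0$. Then
$$\Eis(\cK^\mu)\cong\Eis(\cK^{s\cdot\mu})\oplus\big(\Theta_z\otimes\RG(\Jac\times\PP^{r-1},\Qlb)[g+r-1]\big).$$
\end{Cor}

\subsubsection{} As in \cite{L1}, the Hecke property of a theta-sheaf means the existence of the isomorphisms in i). We do not prove that they can be chosen compatibly with convolution and fusion. Nor do we prove braid relations for the isomorphisms of Theorem~\ref{ThA}.

\section{Preliminaries}

\subsection{The action along a root}\label{s_action} Write $\{\cdot,\cdot\}$ for the Deligne pairing, so that $\{\cA,\cO(D)\}=\Nm_D(\cA|_D)$. The fibre of $\cL_T$ at $\cF$ is $\bigotimes_{\check\alpha>0}\{\cL_\cF^{\check\alpha},\cL_\cF^{\check\alpha}\}^{-1}$. Hence
\begin{equation}\label{eqL}
(\cL_T)_{\cF\otimes\cA^\eta}\cong(\cL_T)_\cF\otimes\{\cL_\cF^{\kappa(\eta)},\cA\}\otimes\{\cA,\cA\}^{\kappa(\eta,\eta)/2}.
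\end{equation}
For $\eta\in\Lambda^\sharp$ the automorphism $y\mapsto\cA^\eta\cdot y$ of \cite{L1, L2} is given by an $N$-th root of the last two factors. If $\eta$ is a root of $\check G_n$, then $\kappa(\eta)$ and $\kappa(\eta,\eta)/2$ are divisible by $N$, and the root in question is the evident one, up to a constant line on each component. Indeed, the two choices come from $\theta$-data on $\ZZ$ with the same form, and they agree over the curve of line bundles $\cO(x')$, $x'\in X$. Put $m_x^\eta(y)=\cO(-x)^\eta\cdot y$. This map raises $\mu$ by $\eta$.

Let $\Pic^\mu_T$ be the scheme of torsors in $\Bun_T^\mu$ trivialized at $x$, and $\Pict{}_T^\mu$ the restriction of the gerb to it. Then $\Bun_T^\mu=\Pic_T^\mu\times B(T)$, and $T$ acts on $\cL_T$ by $-\kappa(\mu)$. So for $\mu\in\Lambda^\sharp$ we get
$$\Bunt_T^\mu=\Pict{}_T^\mu\times B(T).$$
The maps $m_x^\eta$ and $y\mapsto w*y$ respect this product, because $B(T)$ is simply connected. For the same reason the Jacobian $\Jac$ of line bundles trivialized at $x$, acting along a root, acts through the first factor.

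\subsection{Known results}\label{s_known} We use the following statements. The numbering is that of arXiv:1409.4071.

\smallskip\noindent(E1) (\cite{L1}, Corollary~5.1 and Appendix~A.) The stratum of $\Bunb_B$ with defect of degree $\theta$ is $X^\theta\times\Bun_B$. The $*$-restriction of $\IC_\zeta$ to it is a direct sum over the decompositions $\theta=\sum_{\beta\in J}k_\beta\beta$ with $k_\beta\ge0$. Each summand is the direct image from $\prod X^{(k_\beta)}\times\Bun_B$ of a perverse rank one local system, shifted by $[\sum k_\beta]$. Its tensor product with $\tilde\gq^*\cS$ is a shift of the inverse image of $\cS$ under $((D_\beta),y)\mapsto\prod\cO(-D_\beta)^\beta\cdot y$. This also holds over finite fields, each shift $[1]$ being accompanied by the twist $(\frac12)$.

\smallskip\noindent(E2) (\cite{L1}, Theorem~2.2, Propositions~3.1 and~3.2.) One has
$$\H_G^\nu\Eis(\cS)\cong\bigoplus_\eta V^\nu(\eta)\otimes(\Eis\boxtimes\on{id})\H_T^\eta(\cS),$$
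where $\H^\eta_T[-1]$ is the inverse image under $(y,x')\mapsto m^\eta_{x'}(y)$. This comes from an isomorphism on $\Bunb_{\tilde B}$. Namely, apply the Hecke functor at $x$ to $\IC_\zeta$ and twist the $T$-torsor by $w_0(\nu)x$. The result is $\bigoplus_\theta V^\nu(\theta+w_0\nu)\otimes i_{\theta!}\IC_\zeta$, where $i_\theta$ adds the defect $\theta x$. The compactly supported cohomology of the Satake sheaf of $V^\nu$ along the semi-infinite orbit of index $\eta$ is $V^\nu(\eta)[-\<\eta,2\check\rho\>]$.

\smallskip\noindent(E3) (\cite{L1}, Theorem~2.5.) One has $\Eis\cong\Eis_M^G\circ\Eis^M$, where $\Eis^M$ is the principal Eisenstein functor of a standard Levi subgroup $M$.

\smallskip\noindent(E4) (\cite{L2}, Proposition~2.2; \cite{L1}, Section~3.6 and Appendix~A.) For a $\check T^\sharp$-local system $E$, the eigen-sheaf $\cK_E$ is an irreducible local system on each $\Bunt_T^\mu$, $\mu\in\Lambda^\sharp$. Its inverse image under $X^{(k)}\times\Bunt_T\to\Bunt_T$, $(D,y)\mapsto\cO(-D)^\eta\cdot y$, is $(E^{-\eta})^{(k)}\boxtimes\cK_E$. One has $w*\cK_E\cong\cK_{{}^wE}$. If $E^\beta$ is nontrivial, then $\cK_E$ is $\beta$-regular. By construction $\cK$ has finite monodromy.

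\smallskip
We also use (E1) and (E2) for a Levi subgroup $M$ of semisimple rank one. The Zastava spaces of $M$ are among those of $G$, so (E1) for $M$ follows from (E1) for $G$. The proof of (E2) in \cite{L1} rests on the twisted Satake equivalence and its weight functors. These are constructed in \cite{FL} for Levi subgroups as well, and the proof applies to $M$ unchanged.

\subsection{Semisimple complexes}\label{s_ss} A complex is \emph{semisimple} if it is a locally finite sum of shifts of irreducible perverse sheaves of geometric origin. Its class is $[A]=\sum_iv^i[{}^p\H^iA]$, a locally finite $\ZZ[v^{\pm1}]$-combination of irreducible perverse sheaves.

Two locally bounded complexes which are isomorphic over each quasi-compact open are isomorphic. Indeed, the sets of isomorphisms form a tower of torsors under algebraic groups, and such a tower is Mittag-Leffler. So the decomposition theorem \cite{BBD, Su} holds globally on our stacks, and $[A]$ determines $A$. We use two standard principles.

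\smallskip\noindent(P1) Let $A_j$ be finitely many pure complexes of weight zero over a finite field, and $c_j,n_j\in\ZZ$. Suppose that $\sum c_jq^{n_j}\on{tr}(A_j)=0$ on $\Fq$-points, for all extensions $\Fq$ of some finite extension. Then $\sum c_jv^{2n_j}[A_j]=0$. To see this, apply (\cite{La}, Th\'eor\`eme~1.1.2) and sort the constituents by weight.

\smallskip\noindent(P2) Finitely many semisimple complexes on a quasi-compact open can be spread out, together with $X$, over a finitely generated ring. A general closed fibre has the same irreducible constituents with the same multiplicities (\cite{BBD}, Section~6.1). So a relation between their classes holds over $k$ once it holds for all curves over $\bar{\mathbb F}_p$.

\section{Traces of Frobenius in rank one}

In this section and the next, $\alpha$ is a simple coroot, $M$ the corresponding Levi subgroup, $B(M)=B\cap M$, and $\beta=\delta\alpha$. Let $s$ be the reflection and put $\sigma(y)={}^sy$, so that $s*y=\Omega^{-\beta}\cdot\sigma(y)$.

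\subsection{The constant term} Let all the data be defined over $\mathbb F_{q_0}\supset\mu_N$, and let $\Fq$ be an extension of degree divisible by $N$. Trace functions of objects of $\D_\zeta$ are \emph{genuine}. This means that they are functions of pairs $(\cF,l)$ with $0\ne l\in\cL_\cF$, which transform under scaling of $l$ by a character $\chi$ of $\Fq^*$ of order $N$. Since $\chi$ is trivial on $\mathbb F_{q_0}^*$, constants in isomorphisms of line bundles play no role. Let $q^{-1/2}$ denote the trace of Frobenius on $\Qlb[1](\frac12)$.

On genuine functions on $\Bunt_T(\Fq)$ define $(m_\cA f)(y)=f(\cA^{-\beta}\cdot y)$ and $(\sigma f)(y)=f(\sigma y)$. Then $\sigma m_\cA\sigma=m_{\cA^{-1}}$, and the involution $s_*=\sigma m_\Omega$ is the twisted action of $s$. Summing over effective divisors, put
$$\sZ=\sum_Dq^{-\deg D}m_{\cO(D)},\qquad \sZ^+=\sum_Dm_{\cO(D)}.$$
Let $\Eis_0(f)(\cF_M)$ be the sum of $q^{-\<\mu,\check\alpha\>/2}f(y)$ over the $B(M)$-reductions of $\cF_M$, where $y\in\Bunt_T^\mu$ is the induced point. By (E1), the functor $\Eis^M$ acts on functions as $\Eis_0\circ\sZ$, up to a constant independent of $\mu$.

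For $y=(\cF,l)$ put $\cV=\cL_\cF^{\check\alpha}$. For a genuine function $\Phi$ on $\Bunt_M(\Fq)$, let $\Av(\Phi)(y)$ be its mean value over the classes in $\H^1(X,\cV)$ of $B(M)$-torsors inducing $\cF$. The next lemma is the metaplectic Gindikin--Karpelevich formula (cf.~\cite{Gao}) in our normalization.

\begin{Lm}\label{LmGK} For $f$ of finite support and $y\in\Bunt_T^\mu(\Fq)$ one has
$$\Av(\Eis_0(\sZ f))(y)=q^{-\<\mu,\check\alpha\>/2}\big(\sZ f+q^{1-g}\sigma\sZ^+f\big)(y).$$
\end{Lm}
\begin{proof} Put $f_1=\sZ f$. The given reduction contributes the first term. Any other reduction is a rational splitting of the extension. It has a polar part $(D,u)$, where $u$ generates $\cV(D)/\cV$, and its $T$-torsor is $\cF'={}^s(\cF\otimes\cO(D)^\alpha)$. Each pair $(D,u)$ occurs for exactly one class in $\H^1(X,\cV)$, and then $q^{h^0(\cV)}$ times. By Riemann--Roch, these reductions contribute
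$$q^{-\<\mu,\check\alpha\>/2}\,q^{1-g}\sum_{D,u}q^{-\deg D}f_1(\cF',l').$$
Here $l'$ is the image of $l$ under $(\cL_T)_\cF\cong(\cL_M)_{\cF_M}\cong(\cL_T)_{\cF'}$.

By (\ref{eqL}) this isomorphism is a trivialization of $\{\cV(D),\cO(D)\}^{\kappa(\alpha,\alpha)/2}$. We claim that it is $\Nm_D(u)^{\kappa(\alpha,\alpha)/2}$, up to a constant. The triples $(\cF,D,u)$ with $u$ arbitrary form a vector bundle over $\Bun_T^\mu\times X^{(\deg D)}$. The ratio of the two trivializations is invertible outside the irreducible divisor $\Nm_D(u)=0$. It is invariant under $T=\on{Aut}(\cF)$, which scales $u$. So it has order zero along this divisor, and is constant.

The character $\chi^{\kappa(\alpha,\alpha)/2}$ has order $\delta$. Hence the sum over $u$ vanishes unless $D=\delta D'$. In that case $\Nm_D(u)=\Nm_{D'}(u)^\delta$, and therefore
$$f_1(\cF',l')=(\sigma f_1)(\cO(D')^\beta\cdot y)=(\sigma m_{\cO(D')}f_1)(y).$$
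The number of generators $u$ is $q^{\deg D}\prod_{x'\in D'}(1-q^{-\deg x'})$. Finally, a comparison of Euler factors gives $\sum_{D'}\prod_{x'\in D'}(1-q^{-\deg x'})\,m_{\cO(D')}=\sZ^+\sZ^{-1}$.
\end{proof}

\begin{Pp}\label{PpTr} Let $\Pi$ be either $m_\cA-1$ with $\deg\cA=0$, or $(m-1)(m-q)(m-q^{-1})$ with $m=m_{\cO(x)}$. For $f$ of finite support,
$$\Eis_0\big(\sZ(1-s_*)\Pi f\big)=0.$$
\end{Pp}
\begin{proof} Group the divisors into linear systems and apply Riemann--Roch. This gives
$$q^{1-g}\sigma\sZ^+s_*=\sZ+\Xi,\qquad \Xi=\sum_{\cA\in\Pic(\Fq)}\frac{q^{-\deg\cA}-q^{1-g}}{q-1}\,m_\cA .$$
It follows that $(\sZ+q^{1-g}\sigma\sZ^+)(1-s_*)=\Xi(s_*-1)$. The operator $\Xi$ annihilates $m_\cA-1$ for $\deg\cA=0$, and also $(m-1)(m-q)$. Conjugation by $s_*$ inverts every $m_\cA$, so $\Xi\Pi=\Xi s_*\Pi=0$. By Lemma~\ref{LmGK}, the function $\Phi=\Eis_0(\sZ(1-s_*)\Pi f)$ satisfies $\Av(\Phi)=0$.

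The function $\Phi$ lives on finitely many components of $\Bun_M$. All but finitely many of their $\Fq$-points have a reduction with $\H^1(X,\cV)=0$, and at such a point $\Phi$ equals its mean. So $\Phi$ has finite support. Identify $\Qlb$ with $\mathbb C$. Unfolding one factor expresses $\sum_{\cF_M}|\Phi(\cF_M)|^2/|\on{Aut}\cF_M|$ as a finite linear combination of values of $\overline{\Av(\Phi)}$. Hence $\Phi=0$.
\end{proof}

\subsection{Consequences for sheaves} Let $k$ be arbitrary again. For $\mu\in\Lambda^\sharp$ let $Y^\mu$ be the component of $\Bunb_{\tilde B(M)}$ over $\Bunt_T^\mu$. The map $Y^\mu\to\Pict{}_T^\mu\times\Bunt_M$ is representable and proper. Let $\cE^\mu$ be the direct image of $\IC_\zeta$ under it. Define ${}'\cE^\mu$ in the same way from $Y^{s\cdot\mu}$, which we map to $\Bunt_T^\mu$ by $\tilde\gq$ followed by $y\mapsto s*y$. Both complexes are semisimple.

Let $a$ be the action of $\Jac$ along $\beta$ on $\Pict{}_T^\mu\times\Bunt_M$. Call a complex $\cC$ \emph{invariant} if $a^*\cC\cong\pr^*\cC$. Consider the formal series
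$$e(t)=\sum_{\lambda\in\Lambda^\sharp}[\Eis(\cK^{\mu_0+\lambda})]\,t^\lambda,\qquad \Delta_\beta=t^\beta+t^{-\beta}-v^2-v^{-2},$$
on which $W$ acts by $w(t^\lambda)=t^{w\lambda}$.

\begin{Cor}\label{CorTr} i) The complexes $\cE^\mu$ and ${}'\cE^\mu$ become isomorphic after their invariant irreducible summands are removed.

\noindent ii) The series $\Delta_\beta\,e(t)$ is $s$-invariant.
\end{Cor}
\begin{proof} i) The first case of Proposition~\ref{PpTr}, with (P1) and (P2), shows that the class $[\cE^\mu]-[{}'\cE^\mu]$ has the same inverse image under $a$ and $\pr$. Both maps are smooth with connected fibres, so they preserve irreducibility up to a shift. Thus for each $P$ occurring in this class, $a^*P\cong\pr^*P'$ for some $P'$. Restriction to $0\in\Jac$ gives $P'\cong P$.

ii) Apply the second case to the trace function of $\cK^\mu$. Using (E4), (P1) and (P2) we get isomorphisms of semisimple complexes on $\Bunt_M$, to which we apply $\Eis_M^G$. By (E3), the series $F=\Delta_\beta(e-s(e))$ satisfies $(t^\beta-1)F=0$. Since $s\lambda-\lambda\in\ZZ\beta$, this forces $s(F)=F$. But also $s(F)=-F$, so $F=0$.
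\end{proof}

\section{Proof of Theorem~\ref{ThA}}

\subsection{Negligible kernels} A \emph{kernel} is a complex $\cC$ on $\Pict{}_T^\mu\times\Bunt_M$ on which $\mu_N\times\mu_N$ acts by $(\zeta^{-1},\zeta)$. For $\cS\in\D_\zeta(\Bunt_T^\mu)$, let $\cS\star\cC$ be the direct image of $\cS\otimes\cC$ to $B(T)\times\Bunt_M$. Call $\cC$ \emph{negligible} if $\cS\star\cC=0$ for all $\beta$-regular $\cS$. Negligible kernels form a thick subcategory, stable under the Hecke functors of $M$ at $x$ and under $m_x^\beta$. Negligibility can be tested over the strata of a stratification of $\Bun_M$.

\begin{Lm}\label{LmNeg} If $\cS$ is $\beta$-regular, then $a_!\pr^*\cS=0$ for the action $a$ of $\Jac$ along $\beta$. Invariant kernels are negligible.
\end{Lm}
\begin{proof} The map $\Jac\to\Bun_1^0$ is a $\Gm$-torsor, so its $!$-direct image of $\Qlb$ is a cone of a map between shifted constant sheaves. This gives the first claim. If $\cC$ is invariant, then by a change of variable $\RG(\Jac,\Qlb)\otimes(\cS\star\cC)\cong(a_!\pr^*\cS)\star\cC=0$.
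\end{proof}

For $g=0$ it follows that $\beta$-regular complexes vanish. We assume $g\ge1$ for the rest of this section.

Let $\check\omega$ be the fundamental weight with $\<\alpha,\check\omega\>=1$. Let $h\in\H^2(\Bun_T)$ be the first Chern class of $\cF\mapsto(\cL_\cF^{\check\omega})_x$. Through the two maps $Y^\mu,Y^{s\cdot\mu}\to\Bunt_T^\mu$ it gives morphisms
$$h:\cE^\mu\to\cE^\mu[2],\qquad h':{}'\cE^\mu\to{}'\cE^\mu[2].$$
Let $\bar\D$ be the additive category of kernels modulo the morphisms that factor through a negligible kernel. A \emph{pair} is an object $\cC$ of $\bar\D$ with a morphism $\cC\to\cC[2]$ in $\bar\D$.

\begin{Pp}\label{PpPair} For all $\mu\in\Lambda^\sharp$ the pairs $(\cE^\mu,h)$ and $({}'\cE^\mu,h')$ are isomorphic.
\end{Pp}

\subsection{Unstable strata} Let $\nu\in\Lambda$ with $\<\nu,\check\alpha\><2-2g$. Then $S^\nu=\Bun_{B(M)}^\nu$ is a Harder--Narasimhan stratum of $\Bun_M$. It is a gerb over $\Bun_T^\nu$ under a vector group, and we identify their derived categories.

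The preimage of $S^\nu$ in $Y^\mu$ has a \emph{closed part}, where the two reductions agree generically. The complementary \emph{open part} is a Zastava space. The closed part is described by (E1). The $!$-direct image of $\IC_\zeta$ along the fibres of the Zastava space is given by (\cite{L1}, Theorem~5.2). Exactly as in the proof of (\cite{L1}, Proposition~7.3), the outcome is the following.

\begin{Lm}\label{LmStr} The closed part contributes to the $*$-restriction of $\cE^\mu$ over $S^\nu$ only if $\mu=\nu+k\beta$ with $k\ge0$. The open part contributes only if $\mu=s\nu+k\beta$ with $k\ge 0$. The contribution is the direct image, under $X^{(k)}\times S^\nu\to\Pic_T^\mu\times S^\nu$, of the shifted rank one local system defined by the map
$$(D,y)\mapsto\cO(-D)^\beta\cdot y,\qquad\text{respectively}\qquad(D,y)\mapsto\cO(-D)^\beta\cdot\sigma y .$$
The class $h$ acts on it through its inverse image under the same map. For the closed part, the shift is $[k]$ relative to the perverse normalization.
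\end{Lm}

For $k>2g-2$ the scheme $X^{(k)}$ is a projective bundle over $\Pic^k$. So in this range the contribution is negligible, by Lemma~\ref{LmNeg}. All this applies to ${}'\cE^\mu$ as well, after composing with $y\mapsto s*y$.

\subsection{Proof of Proposition~\ref{PpPair}} In Steps 1--3 assume that $\<\mu,\check\alpha\>$ is large. Write $\mu'=s\cdot\mu$, $\cE=\cE^\mu$, ${}'\cE={}'\cE^\mu$ and $S_k=S^{\mu'-k\beta}$. Let $i_k$ be the inclusion of the preimage of $S_k$ in $\Pict{}^\mu_T\times\Bunt_M$.

By Corollary~\ref{CorTr} and Lemma~\ref{LmNeg}, there are morphisms of complexes $\phi:{}'\cE\to\cE$ and $\psi:\cE\to{}'\cE$ which are inverse to each other in $\bar\D$. Put
$$\xi=\psi h\phi-h'\in\Ext^2({}'\cE,{}'\cE).$$
We must show that $\xi$ factors through a negligible kernel.

\Step1 Choose $E$ with $E^\beta$ nontrivial. For a kernel $\cC$, let $\cC_E$ be the direct image of $\cK_E\otimes\cC$ to $\Bunt_M$. This functor kills negligible kernels, so $\phi_E$ and $\psi_E$ are inverse isomorphisms. We claim that $\xi_E$ vanishes over each $S_k$.

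Over $S_k$, only the closed part contributes to ${}'\cE_E$. Only the open part contributes to $\cE_E$, because the closed part is negligible. By Lemma~\ref{LmStr} and (E4), each of the two restrictions is, up to a shift, the tensor product of a local system on $S_k$ with
$$\RG(X^{(j)},(E^{\pm\beta})^{(j)})={\wedge}^j\H^1(X,E^{\pm\beta})[-j].$$
Here $j=k$ for ${}'\cE_E$, and $j=2g-2-k$ for $\cE_E$ (the restriction is zero if $j<0$).

The maps from $X^{(j)}\times S_k$ to $\Bun_T$ are $\Omega^{-\beta}\cO(D)^\beta\cdot\sigma y$ and $\cO(-D)^\beta\cdot\sigma y$, respectively. In both cases the inverse image of $h$ is $\sigma^*h\in\H^2(S_k)$ plus a class from $\H^2(X^{(j)})$. The latter acts by zero, since the displayed complex is concentrated in one degree. So $h$ and $h'$ both act as multiplication by $\sigma^*h$, which commutes with $\phi_E$. The claim follows.

\Step2 The support of ${}'\cE$ lies over the closed union of the strata $S^{\mu'-j\alpha}$, $j\ge0$, in which $S_0$ is open. The $*$-restrictions of ${}'\cE$ over the strata other than the $S_k$ vanish. So do the $!$-restrictions, because $\DD({}'\cE)$ is the analogous kernel for $\zeta^{-1}$.

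The complex $i_0^*{}'\cE$ is a rank one local system on the graph of a map $S_0\to\Pic_T^\mu$. Hence its group $\Ext^2$ is $\H^2(S_0)$. After the functor of Step~1 this group acts on a nonzero local system, and the action is faithful, as one sees by taking traces. Therefore $i_0^*\xi=0$.

So $\xi$ factors through the $*$-restriction of ${}'\cE$ to the closed complement of $S_0$. If $g=1$, this restriction is negligible, since $k>2g-2$ for all $k\ge1$. This settles the case $g=1$.

\Step3 Let $g\ge2$. By Lemma~\ref{LmStr}, $i_k^*{}'\cE=f_{k!}\cC_k[k]$, where $\cC_k$ is a perverse rank one local system and $f_k:X^{(k)}\times S_k\to\Pic_T^\mu\times S_k$. The map $f_k$ is the Abel--Jacobi map of $X^{(k)}$ followed by a finite map.

For $k=2$ the Abel--Jacobi map is semismall. For $k\ge3$ its fibres have dimension at most $k-2$, by Clifford's theorem and Riemann--Roch. So for $k\ge2$ the complex $i_k^*{}'\cE$ lies in perverse degrees $\le-2$. By duality $i_k^!{}'\cE$ lies in degrees $\ge2$, and $\Hom(i_k^*{}'\cE,i_k^!{}'\cE[2])=0$.

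The map $f_1$ is finite. It is generically injective, because $\cO(\delta x_1)\cong\cO(\delta x_2)$ for only finitely many pairs $x_1\ne x_2$. So $i_1^*{}'\cE[-1]$ and $i_1^!{}'\cE[1]$ are irreducible perverse sheaves, and $\dim\Hom(i_1^*{}'\cE,i_1^!{}'\cE[2])\le1$. We conclude that the kernel of $i_0^*$ on $\Ext^2({}'\cE,{}'\cE)$ has dimension at most one.

Let $\epsilon=c_1(\tilde\gp^*\cL_M)-c_1(\tilde\gq^*\cL_T)\in\H^2(Y^{\mu'})$. It acts on ${}'\cE$. Over $S_0$ the two line bundles agree, so $i_0^*\epsilon=0$. Now restrict $\epsilon_E$ to $B(T)\to S_1$, where $T$ acts by automorphisms of a split torsor. By (\ref{eqL}) and the argument of Step~1, it becomes multiplication by $\pm\kappa(\beta)\in\H^2(B(T))$. It acts on a multiple of $\H^1(X,E^{\beta})$, which is nonzero because $g\ge2$. Thus $\epsilon_E\ne0$ over $S_1$.

Hence $\epsilon$ spans the kernel of $i_0^*$, and $\xi=c\,\epsilon$ for a scalar $c$. Step~1 for $S_1$ gives $c=0$. The proposition is proved for $\<\mu,\check\alpha\>$ large.

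\Step4 Let $\mu$ be arbitrary. Over all sufficiently unstable strata $\cE^\mu$ is negligible, by Lemma~\ref{LmStr}. Only finitely many of its irreducible summands meet the quasi-compact complement of these strata. So $\cE^\mu$ is isomorphic in $\bar\D$ to a finite sum of shifted irreducible perverse sheaves.

The endomorphism algebra of such a sum has a nilpotent ideal of finite codimension. This property passes to quotients and subalgebras, hence to the endomorphism algebra of the pair $(\cE^\mu,h)$. The same holds for ${}'\cE^\mu$. By the Krull--Schmidt theorem in the idempotent completion, these pairs can be cancelled from direct sums.

Let $\H_x$ be the Hecke functor of $M$ at $x$ for the representation with weights $\beta,0,-\beta$. The decomposition in (E2) takes place on the Drinfeld compactification, so it commutes with $h$. It gives an isomorphism of pairs
$$\H_x(\cE^\mu,h)\cong\bigoplus_{j=-1}^1(m_x^{j\beta})^*(\cE^{\mu+j\beta},h).$$
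The same formula holds for $({}'\cE^\mu,h')$, since $s$ exchanges $m_x^\beta$ and $m_x^{-\beta}$. By cancellation, the proposition for $\mu$ and $\mu+\beta$ implies it for $\mu-\beta$. Descending induction completes the proof. \qed

\subsection{End of the proof of Theorem~\ref{ThA}} Put $\bar M=M/[M,M]$. The character $\check\omega$ identifies $T$ with $\Gm\times\bar M$. For both $Y^\mu$ and $Y^{s\cdot\mu}$, the map to $B(\bar M)$ factors through $\Bun_M$. So for both of them the map to $\Bunt_T^\mu\times\Bunt_M$ factors through one and the same stack
$$\mathcal B=B(\Gm)\times\Pict{}_T^\mu\times\Bunt_M .$$
Let $h_0\in\H^2(B(\Gm))$ be the universal Chern class. The graph $Y^\mu\to B(\Gm)\times Y^\mu$ is a $\Gm$-torsor with Chern class $h-h_0$. So the $!$-direct image of $\IC_\zeta$ to $\mathcal B$ is the fibre of $h-h_0:\cE^\mu[-2]\to\cE^\mu$. For $Y^{s\cdot\mu}$ it is the fibre of $h'-h_0$ on ${}'\cE^\mu$. These two complexes on $\mathcal B$ define the functors $\cS\mapsto\Eis^M(\cS)$ and $\cS\mapsto\Eis^M(s*\cS)$.

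Take the Verdier quotient of $\D(\mathcal B)$ by the complexes whose integral transform kills all $\beta$-regular $\cS$. Inverse images of negligible kernels vanish in it. By Proposition~\ref{PpPair} the two arrows above become isomorphic there, and hence so do their fibres. An isomorphism in the quotient is a roof of morphisms whose cones kill $\beta$-regular complexes. It therefore gives an isomorphism of functors $\Eis^M(s*\cS)\cong\Eis^M(\cS)$ on $\beta$-regular $\cS$. By (E3), the theorem holds for $w=s$.

In general take a reduced expression $w=s_l\cdots s_1$, with simple roots $\beta_j$ of $\check G_n$. The complex $(s_{j-1}\cdots s_1)*\cS$ is $\beta_j$-regular if and only if $\cS$ is regular along $s_1\cdots s_{j-1}\beta_j$. These roots are exactly the $\beta\in J$ with $w\beta\notin J$. It remains to compose the $l$ isomorphisms. \qed

\subsection{Proof of Proposition~\ref{PpC}} Choose $E$ with $E^{\beta_1}$ nontrivial and $E^{\beta_1+\beta_2}$ trivial. Then $\cK_E$ is regular along $\beta_1$ and $\beta_2$. Put $\cK'=s_1*\cK_E$. It corresponds to a local system which is trivial along $\beta_2$. If the functional equation held for $w=s_1$ and $w=s_2s_1$ on each component of $\cK_E$, we would get $\Eis(s_2*\cK'^\mu)\cong\Eis(\cK'^\mu)$ for all $\mu$.

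Let $\cF$ be induced from a point of $\Bun_T^\nu$, with $\nu\in\Lambda^\sharp$ very antidominant. Take $\mu=\nu+k\beta_2$ with $k$ large. Then $s_2\cdot\mu-\nu$ is a negative multiple of $\beta_2$. So $\cF$ has no generalized reduction of degree $s_2\cdot\mu$, and $\Eis(s_2*\cK'^\mu)$ vanishes at $\cF$.

A generalized reduction of degree $\mu$ has the same line in the first fundamental representation as the Harder--Narasimhan reduction. So the fibre of $\Eis(\cK'^\mu)$ at $\cF$ is computed in the Levi subgroup of $\alpha_2$. By Lemma~\ref{LmStr} it is an extension of shifts of $\RG(X^{(k)},\Qlb)$ and $\RG(X^{(k')},\Qlb)$, each repeated $\on{rk}\cK'$ times, where $k'<k$. Their total dimensions differ, so the fibre is nonzero. \qed

\section{Theta-sheaves}

From now on components are indexed by $\lambda=\mu-\mu_0$. We write
$$\cK_\lambda=\cK^{\mu},\qquad e_\lambda=\Eis(\cK^\mu),\qquad\CT_\lambda=\CT^\mu,\qquad a_\lambda=a(\mu).$$
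Explicitly, $a_\lambda=2\hgt(\lambda)+(g-1)\sum_{\beta\in J}(2\hgt(\beta)-1)$. The \emph{degree} of an element of $\QQ((v^{-1}))$ is its highest power of $v$. We call a function of $v$ \emph{symmetric} if it is invariant under $v\mapsto v^{-1}$.

\subsection{The residue} Let $\Irr$ be the set of irreducible perverse sheaves occurring in the $e_\lambda$, and write $[e_\lambda]=\sum_{P\in\Irr}m_P(\lambda)P$. The multiplicities $m_P(\lambda)\in\ZZ_+[v^{\pm1}]$ are symmetric, by the relative hard Lefschetz theorem. Put $\Delta=\prod_{\beta\in J}\Delta_\beta$ and
$$\Delta\,e(t)=\sum_PQ_P(t)\,P .$$

\begin{Lm}\label{LmQ} Each $Q_P$ is a $W$-invariant Laurent polynomial in $t$. Only finitely many $P\in\Irr$ are nonzero on a given quasi-compact open $U$.
\end{Lm}
\begin{proof} A simple reflection $s_\beta$ permutes $J-\{\beta\}$. So $\Delta\,e(t)$ is $W$-invariant by Corollary~\ref{CorTr}. The $\lambda$ with $e_\lambda|_U\ne0$ lie in a translate of the cone spanned by $J$, and a $W$-invariant subset of such a translate is finite. So $\Delta\,e(t)|_U$ has finitely many terms. Dividing by $\Delta$, expanded in this cone, recovers $e(t)|_U$.
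\end{proof}

Let $t_0$ be the point given by $t_0^\lambda=v^{-2\hgt(\lambda)}$, and put $R_P=Q_P(t_0)$. Since $w_0(t_0)=t_0^{-1}$, the Laurent polynomial $R_P$ is symmetric. With $[j]=(v^j-v^{-j})/(v-v^{-1})$ set
$$R=\prod_{\beta\in J}\frac{[\hgt(\beta)+1]}{[\hgt(\beta)]}\,\big(v^{2\hgt(\beta)-1}+2+v^{1-2\hgt(\beta)}\big)^g .$$
It is symmetric and monic, of degree $d=\sum_{\beta\in J}\big(1+g(2\hgt(\beta)-1)\big)$.

\begin{Pp}\label{PpRes} For each $P\in\Irr$, the function $m_P$ is supported on a single class $z(P)\in\Lambda^\sharp/\Lambda_n$. For each class $z$ there is exactly one $P$ with $z(P)=z$ and $R_P\ne0$. Denote it by $\Theta_z$. Then $R_{\Theta_z}=R$, and $\Theta_z$ satisfies part ii) of Theorem~\ref{ThB}.
\end{Pp}

In Sections~\ref{s_CT}--\ref{s_uniq} we assume $k=\bar{\mathbb F}_p$. Pure means pure of weight zero for some model over a finite field, with the usual Tate twists understood.

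\subsection{Constant terms}\label{s_CT} We identify the components of $\Bunt_T$ by the maps $m_x^\eta$, so that every $\cK_\lambda$ becomes $\cK$. Let $\H^\nu_x$ be the Hecke functor of $G$ at $x$.

\begin{Lm}\label{LmPure} If $F\in\D_\zeta(\Bunt_G)$ is pure, then $\CT_\lambda(F)$ is pure, and
$$[\CT_\lambda(\H^\nu_xF)]=\sum_\eta\dim V^\nu(\eta)\,[\CT_{\lambda+\eta}(F)].$$
\end{Lm}
\begin{proof} We argue as in (\cite{DG}, Section~4). Take a quasi-compact open of $\Bun_G$ containing the images of $\Bun_B^\mu$ and $\Bun_{B^-}^\mu$. Add a level structure at $x$ deep enough to make it a scheme. Let $\Gm$ act on the level structure through a regular dominant cocharacter. Then $\Bun_T^\mu$, with level structure, is open in the fixed locus. Its attractor and repeller are $\Bun_B^\mu$ and $\Bun_{B^-}^\mu$, with level structure.

Lift the action to the punctured total space of $\cL$, and correct it by scalars so that it is trivial over $\Bun_T^\mu$. The inverse image of $F$ is equivariant for the $N$-th power of this action. Braden's theorem \cite{Br} identifies the inverse images of $\gq_!\gp^*F$ and $\gq^-_*(\gp^-)^!F$. The first has weights $\le0$ and the second has weights $\ge0$. This proves purity.

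For the formula, stratify the modifications at $x$ of a $B$-torsor by the semi-infinite orbits. On the stratum where the $T$-torsor changes from $y$ to $m_x^\eta y$, integrate first with the modified $B$-torsor fixed. By the last statement of (E2), the stratum contributes $V^\nu(\eta)\otimes\CT_{\lambda+\eta}(F)$. All these contributions are pure, so their classes add up.
\end{proof}

By Macdonald's formula, the generating series of the Poincar\'e polynomials of $\RG(X^{(k)},\Qlb)[2k]$ is
$$Z_X(t)=\frac{(1+v^{-1}t)^{2g}}{(1-t)(1-v^{-2}t)}.$$
It satisfies $Z_X(t^{-1})=(vt)^{2-2g}Z_X(v^2t)$. Put $Z(t)=\prod_{\beta\in J}Z_X(t^\beta)$.

\begin{Pp}\label{PpCT} One has $\sum_\nu[\CT_\lambda(e_\nu)]\,t^\nu=C_\lambda(t)\,[\cK]$, where
$$C_\lambda(t)=\sum_{w\in W}w\big(t^\lambda Z(t)\big)$$
is expanded in the cone spanned by $J$.
\end{Pp}
\begin{proof} Fix an irreducible perverse sheaf on $\Bunt_T^{\mu_0}$, and let $C'_\lambda(t)$ be its coefficient in the left hand side. By Lemma~\ref{LmQ}, $\Delta C'_\lambda$ is a $W$-invariant Laurent polynomial. So $C'_\lambda$ lies in the fraction field $\mathbb E$ of $\QQ(v)[\Lambda^\sharp]$ and is $W$-invariant.

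Let $\chi_\nu=\sum_\eta\dim V^\nu(\eta)\,t^\eta$. By (E2) and (E4),
\begin{equation}\label{eqH}
\H^\nu_G(e_\lambda)\cong\bigoplus_\eta V^\nu(\eta)\otimes e_{\lambda-\eta}\boxtimes\Qlb[1],\qquad\text{so}\qquad\H^\nu_x\,e(t)=\chi_\nu\,e(t).
\end{equation}
Together with Lemma~\ref{LmPure} this says that $t^\lambda\mapsto C'_\lambda$ is linear over $\QQ(v)[\Lambda^\sharp]^W$. It therefore extends to an $\mathbb E^W$-linear map $\mathbb E\to\mathbb E^W$. Any such map has the form $f\mapsto\sum_ww(Af)$ for some $A\in\mathbb E$.

To find $A$, fix $\theta$ and let $\lambda$ be very antidominant. A generalized reduction of degree $\mu+\theta$ of a torsor in $\Bun_B^\mu$ then agrees generically with the given reduction. Indeed, by degrees, its Pl\"ucker lines map to zero in all but the highest weight lines. By (E1), $[\CT_\lambda(e_{\lambda+\theta})]$ is $[\cK]$ times the coefficient of $t^\theta$ in $Z(t)$.

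On the other hand, expand all rational functions with respect to a total order on $\Lambda^\sharp$ for which $J$ is positive. Let $\lambda$ tend to infinity along a regular antidominant ray. Then $t^{-\lambda}C'_\lambda=A+\sum_{w\ne1}w(A)t^{w\lambda-\lambda}$ tends to $A$. So $A=Z$ for the sheaf $\cK$, and $A=0$ for any other.
\end{proof}

The proposition applies equally to $\DD e_\nu$, which is the Eisenstein series of $\DD\cK$ for $\zeta^{-1}$. So for $P\in\Irr$ there are $c_\lambda(P)\in\ZZ_+[v^{\pm1}]$ with $[\CT_\lambda(\DD P)]=c_\lambda(P)[\DD\cK]$, and
\begin{equation}\label{eqmc}
\sum_\nu\sum_Pm_P(\nu)c_\lambda(P)\,t^\nu=C_\lambda(t).
\end{equation}
For fixed $\lambda$ only finitely many $c_\lambda(P)$ are nonzero, by Lemma~\ref{LmQ}.

Multiply (\ref{eqmc}) by $\Delta$ and evaluate at $t_0$. The $w$-th term of $\Delta C_\lambda$ is $t^{w\lambda}\prod_{\beta\in J}\gamma(t^{w\beta})$, where
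$$\gamma(t)=\frac{(1-v^2t)(1+v^{-1}t)^{2g}}{t(1-t)}.$$
It vanishes at $t_0$ if $wJ$ contains a simple root, that is, for $w\ne w_0$. The term $w=w_0$ gives $v^{2\hgt(\lambda)}\prod_\beta\gamma(v^{2\hgt(\beta)})$. We obtain
\begin{equation}\label{eqR}
\sum_PR_P\,c_\lambda(P)=R\,v^{a_\lambda}\qquad\text{for all }\lambda\in\Lambda^\sharp.
\end{equation}

\subsection{Two degree estimates} Let $b_\lambda=\gp_!\gq^*\cK_\lambda[\dim\Bun_B^\mu-\dim\Bun_T]$ be the contribution of the open stratum to $e_\lambda$. The space $\Hom(b_\lambda,P[-j])$ is dual to
$$\H^j_c(\Bunt_G,b_\lambda\otimes\DD P)=\H^j_c(\Bunt_T^\mu,\cK\otimes\CT_\lambda(\DD P)).$$
The groups $\H^i_c(\Bunt_T^\mu,\cK\otimes\DD\cK)$ vanish for $i>0$ and are nonzero for $i=0$. They are pure of weight $i$, since $\Pic_T^\mu$ is smooth and proper. So the displayed group is pure of weight $j$, and $\deg c_\lambda(P)$ is the largest $j$ for which it is nonzero.

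\begin{Lm}\label{LmLow} If $P[-j]$ is a direct summand of $e_\lambda$, then $\deg c_{\lambda-\theta}(P)\ge j$ for some $\theta$ in the $\ZZ_+$-span of $J$.
\end{Lm}
\begin{proof} The group $\H^j_c(\Bunt_G,e_\lambda\otimes\DD P)$ contains $\H^0_c(\Bunt_G,P\otimes\DD P)\ne0$. Compute it by the defect stratification. By (E1), the strata contribute sums of complexes
$$\RG_c(\Bunt_G,b_{\lambda-\theta}\otimes\DD P)\otimes\bigotimes_\beta\RG(X^{(k_\beta)},\Qlb)[2k_\beta].$$
The last factors lie in degrees $\le0$, and the lemma follows.
\end{proof}

In particular, each $P\in\Irr$ has some $c_\lambda(P)\ne0$. All exponents in $C_\lambda$ are congruent to $\lambda$ modulo $\Lambda_n$, and there is no cancellation in (\ref{eqmc}). So $m_P$ and $c_\bullet(P)$ are supported on one and the same class $z(P)$.

\begin{Lm}\label{LmUp} Let $\lambda$ be sufficiently dominant. Then $\deg c_\lambda(P)\le a_\lambda$ for all $P\in\Irr$. The coefficient of $v^{a_\lambda}$ in $\sum_Pc_\lambda(P)$ is at most $1$.
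\end{Lm}
\begin{proof} We first show that $\sum_Pm_P(\lambda)c_\lambda(P)$ is monic of degree $2a_\lambda$. By (\ref{eqmc}) it is the coefficient of $t^\lambda$ in $C_\lambda$. The $w$-th term of $C_\lambda$ is
$$t^{w\lambda}\prod_{\beta\in J\cap wJ}Z_X(t^\beta)\prod_{\beta\in J-wJ}(vt^\beta)^{2-2g}Z_X(v^2t^\beta).$$
The coefficient of $t^k$ in $Z_X(t)$ is monic of degree $0$. So the contribution of $w$ has degree at most $2\hgt(\lambda-w\lambda)+O(1)$. For $w=w_0$ the top degree is reached by using simple roots only. It equals $2a_\lambda$, with coefficient $1$. For $\lambda$ sufficiently dominant this exceeds the other degrees.

Let $j$ be the maximum of $\deg c_\lambda(P)$, and let $P$ attain it. We claim that $P[-j]$ is a summand of $e_\lambda$. Work over a quasi-compact open containing the support of $b_\lambda$, and pick a nonzero $f:b_\lambda\to P[-j]$. Normalize the twist so that $P[-j]$ is pure of weight zero. Then $\Hom(b_\lambda,P[-j])$ has weight $0$.

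The cone $C$ of $b_\lambda\to e_\lambda$ has weights $\le0$, so $\Hom(C,P[1-j])$ has weights $\ge1$. The obstruction to extending $f$ to $e_\lambda$ therefore vanishes. Hence $e_\lambda$ has a summand $P'[-i]$ with nonzero morphisms $b_\lambda\to P'[-i]\to P[-j]$. The first gives $i\le j$, by the maximality of $j$. The second gives $i\ge j$. So $i=j$ and $P'\cong P$, as claimed.

Thus the coefficient of $v^{2j}$ in $m_P(\lambda)c_\lambda(P)$ is at least that of $v^j$ in $c_\lambda(P)$. Both assertions now follow from the first paragraph.
\end{proof}

\subsection{Proof of Proposition~\ref{PpRes}}\label{s_uniq}
\Step1 After the substitution $t^\beta\mapsto v^{-2\hgt(\beta)}t^\beta$, the series $\Delta^{-1}$ becomes
$$\prod_{\beta\in J}\frac{v^{-2\hgt(\beta)}t^\beta}{(1-v^{2-2\hgt(\beta)}t^\beta)(1-v^{-2-2\hgt(\beta)}t^\beta)}.$$
Each simple root gives one factor $(1-t^\beta)^{-1}$. The remaining factors converge in $\ZZ((v^{-1}))$ at $t=1$, to a monic series $u$ of degree $-2\sum_\beta\hgt(\beta)$. So the coefficient of $t^\eta$ tends to $u$ as $\eta\in\Lambda_n$ goes deep into the cone. Since $\sum m_P(\lambda)t^\lambda=Q_P/\Delta$, we get
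\begin{equation}\label{eqlim}
v^{-2\hgt(\lambda)}m_P(\lambda)\longrightarrow R_P\,u
\end{equation}
as $\lambda\in z(P)$ goes deep into the dominant chamber. Note that $2\hgt(\lambda)+\deg u=a_\lambda-d$.

Call $P$ \emph{residual} if $R_P\ne0$, and put $d_P=\deg R_P\ge0$. By (\ref{eqlim}) the top coefficient of $R_P$ is positive. By symmetry so is the bottom one, in degree $-d_P$. So there is no cancellation in the top degree of (\ref{eqR}), and for residual $P$
\begin{equation}\label{eqwin}
\deg c_\lambda(P)\le a_\lambda+d\qquad\text{for all }\lambda .
\end{equation}

\Step2 Let $\lambda$ be sufficiently dominant. By Lemma~\ref{LmUp},
$$v^{-a_\lambda}c_\lambda(P)=\epsilon_P+c'_P,\qquad c'_P\in v^{-1}\ZZ_+[v^{-1}],$$
where $\epsilon_P\in\{0,1\}$ is nonzero for at most one $P$. By (\ref{eqR}), the sum $\sum R_Pc'_P=R-\sum\epsilon_PR_P$ is symmetric.

Suppose that $c'_P\ne0$ for some residual $P$. Choose such a $P$ with $d_P+\deg c'_P$ maximal. Neither the top nor the bottom terms of the sum can cancel. So its top degree is $d_P+\deg c'_P$, and its bottom degree is at most $-d_P+\deg c'_P$. The two add up to a negative number, which contradicts symmetry.

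Hence $c'_P=0$ for all residual $P$. We conclude that exactly one residual $P$ has $c_\lambda(P)\ne0$. For this $P$ one has $R_P=R$ and $c_\lambda(P)=v^{a_\lambda}$.

\Step3 Let $P$ be any residual sheaf, and let $\lambda\in z(P)$ be very dominant. By (\ref{eqlim}), $P[-j]$ is a summand of $e_\lambda$ for $j=a_\lambda-d+d_P$. Lemma~\ref{LmLow} gives $\theta$ with $\deg c_{\lambda-\theta}(P)\ge j$. By (\ref{eqwin}) we have $\hgt(\theta)\le d$, so Step~2 applies to $\lambda-\theta$. It gives $d_P=d$ and $c_{\lambda-\theta}(P)=v^{a_{\lambda-\theta}}$. Then $a_{\lambda-\theta}\ge j=a_\lambda$, which forces $\theta=0$.

So $c_\lambda(P)\ne0$ for all very dominant $\lambda\in z(P)$. By Step~2, each class $z$ contains exactly one residual sheaf $\Theta_z$, and $R_{\Theta_z}=R$. Now (\ref{eqR}) gives $c_\lambda(\Theta_z)=v^{a_\lambda}$ for every $\lambda\in z$. This is part ii) of Theorem~\ref{ThB} for $\DD\Theta_z$. Exchanging $\zeta$ and $\zeta^{-1}$ gives it for $\Theta_z$.

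\Step4 Let $k$ be arbitrary, and let $U$ be defined by a bound on the Harder--Narasimhan polygon. By the proof of Lemma~\ref{LmQ}, the $Q_P$ with $P|_U\ne0$ are determined by finitely many $e_\lambda|_U$, in a range depending only on the bound. So (P2) applies. Every $P$ has a single class, and in each class at most one $P$ with $P|_U\ne 0$ is residual, with $R_P=R$. There is one as soon as $U$ contains the image of $\Bun_B^\mu$ for some $\mu\in z$, since in the closed fibre $\Theta_z$ has nonzero constant term. Constant terms commute with generic base change, so ii) transfers as well. Letting $U$ grow finishes the proof. \qed

\subsection{Proof of Theorem~\ref{ThB}} The sheaves $\Theta_z$ are pairwise non-isomorphic, because their classes differ. Part ii) is contained in Proposition~\ref{PpRes}.

Part iii) follows from (\ref{eqlim}). Only finitely many $P$ are nonzero on $U$, the limit is zero for $P\ne\Theta_z$, and $R\,u\,v^{2\hgt(\lambda)}$ is monic of degree $a_\lambda$.

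For i), multiply the second formula of (\ref{eqH}) by $\Delta$, take the terms with exponents in $z$, and evaluate at $t_0$. Over each quasi-compact open all the sums are finite. We get
$$R\,[\H^\nu_x\Theta_z]=\chi_\nu(t_0)\,R\,[\Theta_{z-\nu}],$$
and $R$ can be cancelled. By the first formula of (\ref{eqH}), $\H^\nu_G(\Theta_z)$ is a direct summand of a complex of the form $F\boxtimes\Qlb[1]$ with $F$ semisimple. It is therefore of the same form, and is determined by its restriction to $x$. This proves i). \qed

\subsection{Proof of Corollary~\ref{CorD}} Put $F_r=[e_\lambda]-[e_{-\lambda}]$ for $\lambda\in z$, where $r=2\hgt(\lambda)$. Then $F_{-r}=-F_r$, and by Corollary~\ref{CorTr}
$$F_{r+2}+F_{r-2}=(v^2+v^{-2})F_r .$$
Hence $F_r=(v^r-v^{-r})F$, with $F$ independent of $r$. Over a quasi-compact open, $e_{-\lambda}$ vanishes for large $r$. So (\ref{eqlim}) gives $F=R\,u\,[\Theta_z]$. Here $u=(v^2-v^{-2})^{-1}$ and $R=[2](v+2+v^{-1})^g$. Therefore $F_r=[r](v+2+v^{-1})^g[\Theta_z]$, which is the assertion. \qed

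\begin{thebibliography}{Gao2}
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, Faisceaux pervers, Ast\'erisque 100 (1982).
\bibitem[Br]{Br} T. Braden, Hyperbolic localization of intersection cohomology, Transform. Groups 8 (2003), 209--216.
\bibitem[BG]{BG} A. Braverman, D. Gaitsgory, Geometric Eisenstein series, Invent. Math. 150 (2002), 287--384.
\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, Geometric constant term functor(s), arXiv:1311.2071.
\bibitem[FH]{FH} J. F\ae rgeman, A. Hayash, Parabolic geometric Eisenstein series and constant term functors, arXiv:2507.13930.
\bibitem[FL]{FL} M. Finkelberg, S. Lysenko, Twisted geometric Satake equivalence, J. Inst. Math. Jussieu 9 (2010), 719--739.
\bibitem[GL]{GL} O. Gabber, F. Loeser, Faisceaux pervers $\ell$-adiques sur un tore, Duke Math. J. 83 (1996), 501--606.
\bibitem[Ga]{Ga} D. Gaitsgory, Eisenstein series and quantum groups, Ann. Fac. Sci. Toulouse 25 (2016), 235--315.
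\bibitem[Gao]{Gao} F. Gao, The Gindikin--Karpelevich formula and constant terms of Eisenstein series for Brylinski--Deligne extensions, arXiv:1410.7624.
\bibitem[Gao2]{Gao2} F. Gao, Distinguished theta representations for certain covering groups, arXiv:1602.01880.
\bibitem[KP]{KP} D. Kazhdan, S. J. Patterson, Metaplectic forms, Publ. Math. IH\'ES 59 (1984), 35--142.
\bibitem[LL]{LL} V. Lafforgue, S. Lysenko, Geometrizing the minimal representations of even orthogonal groups, arXiv:1101.1408.
\bibitem[La]{La} G. Laumon, Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil, Publ. Math. IH\'ES 65 (1987), 131--210.
\bibitem[L1]{L1} S. Lysenko, Geometric Eisenstein series: twisted setting, J. Eur. Math. Soc. 19 (2017), 3179--3252; arXiv:1409.4071.
\bibitem[L2]{L2} S. Lysenko, Twisted geometric Langlands correspondence for a torus, Int. Math. Res. Not. 2015, 8680--8723.
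\bibitem[L3]{L3} S. Lysenko, Moduli of metaplectic bundles on curves and theta-sheaves, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006), 415--466.
\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, Spectral decomposition and Eisenstein series, Cambridge Univ. Press, 1995.
\bibitem[SW]{SW} W. Sawin, I. Whitehead, Functional equations of axiomatic multiple Dirichlet series, Weyl groupoids, and quantum algebra, arXiv:2507.08662.
\bibitem[Su]{Su} S. Sun, Decomposition theorem for perverse sheaves on Artin stacks over finite fields, Duke Math. J. 161 (2012), 2297--2310.
\end{thebibliography}

\end{document}
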